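\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\calA}{\mathcal A}
\newcommand{\calP}{\mathcal P}
\newcommand{\calR}{\mathcal R}
\newcommand{\frakA}{\mathfrak A}
\newcommand{\frakB}{\mathfrak B}
\newcommand{\Qbar}{{\overline{\mathbb Q}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title{Ten of Mazur's groups occur infinitely often as Mordell--Weil groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

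\begin{abstract}
We prove that infinitely many elliptic curves over $\QQ$ have exactly five rational points, and that infinitely many have Mordell--Weil group $\ZZ/8\ZZ$. In all, ten of the fifteen groups in Mazur's theorem are shown to be the full group $E(\QQ)$ for infinitely many $j$-invariants. The rank is bounded by an isogeny descent. The curves are supplied by a theorem on prime values of linear forms together with almost prime values of an indefinite binary quadratic form.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Mazur \cite{Maz77}, the torsion subgroup of an elliptic curve over $\QQ$ is one of the fifteen groups
\[
\ZZ/n\ZZ \quad (1\leq n\leq 10 \text{ or } n=12), \qquad \ZZ/2\ZZ\times\ZZ/2n\ZZ \quad (1\leq n\leq 4).
\]
Each of them is the torsion subgroup of infinitely many curves. One expects each of them to also be the \emph{whole} group $E(\QQ)$ infinitely often, since rank $0$ should be common among the curves with a given torsion subgroup.

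For the three groups killed by $2$, this follows from the existence of quadratic twists of rank $0$, cf.~\cite{OS98}. Twisting destroys points of larger order, so for the other groups one has to find curves of rank $0$ in a nonisotrivial family. Zywina \cite{Zyw25a}, \cite[Theorem~4.1]{Zyw26} has done this for a class of rational elliptic surfaces that have a point of order $2$ and whose singular fibers all lie over rational points. Our main result includes three groups, $\ZZ/5\ZZ$, $\ZZ/8\ZZ$ and $\ZZ/2\ZZ\times\ZZ/6\ZZ$, that do not occur on such surfaces and for which the question appears to have been open.

\begin{thm}\label{T:main}
Let $T$ be $\ZZ/n\ZZ$ with $n\in\{1,2,3,4,5,6,8\}$, or $\ZZ/2\ZZ\times\ZZ/2n\ZZ$ with $n\in\{1,2,3\}$. Then the elliptic curves $E/\QQ$ with $E(\QQ)\cong T$ have infinitely many distinct $j$-invariants.
\end{thm}

We do not settle the other five groups; the obstacle is described in \S\ref{SS:aside}. Theorem~\ref{T:main} comes from the following four classes of curves.

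\begin{thm}\label{T:examples}
In each part, $a$ and $b$ are positive integers, and the $p_i$ and $q_i$ are distinct primes greater than $19$.
\begin{enumerate}
\item\label{I:five}
Suppose that $a=p_1$, $b=p_2$ and $a^2-11ab-b^2=-11q_1q_2$, with $a\equiv 4 \pmod{11}$ and $q_1\equiv q_2\equiv 4\pmod 5$. Then the curve
\[
y^2+(b-a)xy-ab^2y=x^3-abx^2
\]
has Mordell--Weil group $\ZZ/5\ZZ$. It is isogenous to a curve with trivial Mordell--Weil group.

\item\label{I:eight}
Suppose that
\[
a=195p_0,\quad b=p_1,\quad b-a=4p_2,\quad b+a=2p_3,\quad 2b^2-a^2=17q_1q_2,
\]
with $a\equiv 6\pmod{17}$, $b\equiv 1\pmod{85}$, $b\equiv 2\pmod{13}$ and $p_0\equiv q_1\equiv q_2\equiv 3\pmod 4$. Then the curve
\[
y^2=x^3+\big(4b^4-2(b^2-a^2)^2\big)x^2+(b^2-a^2)^4x
\]
has Mordell--Weil group $\ZZ/8\ZZ$. It is isogenous to curves with Mordell--Weil groups $\ZZ/4\ZZ$ and $\ZZ/2\ZZ\times\ZZ/4\ZZ$.

\item\label{I:twelve}
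Suppose that
\[
a=p_1,\ \ b=p_2,\ \ 6a+b=p_3,\ \ b-6a=1729p_4,\ \ 3a+b=10p_5,\ \ 12a+b=p_6,
\]
with $a\equiv 1\pmod{91}$, $a\equiv 2\pmod{19}$ and $b\equiv 2\pmod 3$. Then the curve
\[
y^2+(36a^2+6ab+b^2)xy+9a^2b^2(6a+b)^2y=x^3
\]
has Mordell--Weil group $\ZZ/2\ZZ\times\ZZ/6\ZZ$. It is isogenous to curves with Mordell--Weil groups $\ZZ/2\ZZ$, $\ZZ/6\ZZ$ and $\ZZ/2\ZZ\times\ZZ/2\ZZ$.

\item\label{I:three}
Suppose that $a=p_1$, $b=p_2$ and $b-27a=28p_3$, with $a\equiv 2\pmod 7$ and $b\equiv 2\pmod 3$. Then the curve $y^2+bxy+ab^2y=x^3$ has Mordell--Weil group $\ZZ/3\ZZ$.
\end{enumerate}
\end{thm}

The conditions in (\ref{I:twelve}) and (\ref{I:three}) are linear, and the theorem of Green, Tao and Ziegler shows that they can be met. In (\ref{I:five}) and (\ref{I:eight}) we must also control the norm form of a real quadratic field. For this we prove the following.

\begin{thm}\label{T:primes}
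Let $F$ be a real quadratic field with ring of integers $\OO$ and norm $N$. Let $\lambda_1,\ldots,\lambda_k\colon F\to\QQ$, with $k\geq 1$, be pairwise nonproportional $\QQ$-linear maps that satisfy $\lambda_i(1)>0$. Let $M$ be a positive integer and let $\Xi\subseteq\OO$ be a coset of $M\OO$ on which all the $\lambda_i$ take integer values. Assume that no prime divides $N(\xi)\lambda_1(\xi)\cdots\lambda_k(\xi)$ for every $\xi\in\Xi$. Fix $\alpha_0\in\OO$ with $N(\alpha_0)$ prime to $M$.

Then for every $C>0$ there is a $\xi\in\Xi$ such that
\[
\lambda_1(\xi)=p_1,\quad\ldots,\quad \lambda_k(\xi)=p_k,\quad N(\xi)=q_1q_2,
\]
where the $p_i$ and $q_i$ are distinct primes greater than $C$ and $q_1\equiv N(\alpha_0)\pmod M$.
\end{thm}

\subsection{Aside: remarks on the method}\label{SS:aside}

Nothing in this subsection is needed for the proofs.

The technique of using prime patterns to pin down the bad primes in a descent is due to Koymans and Pagano \cite{KP24} and to Zywina \cite{Zyw25a,Zyw25b,Zyw26}. In those papers the discriminant splits into linear factors. This cannot be arranged for a nonisotrivial family over $\QQ$ with a point of order $5$ or $8$, because $X_1(5)$ and $X_1(8)$ have cusps with residue fields $\QQ(\sqrt5)$ and $\QQ(\sqrt2)$, respectively.

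Achenjang and Woo \cite{AW26}, extending work of Green and Sawhney \cite{GS24}, have shown that linear forms and one \emph{definite} quadratic form are simultaneously prime infinitely often when there is no local obstruction. They expect their method to extend to indefinite forms but do not treat them. Theorem~\ref{T:primes} has a weaker conclusion than theirs, since $N(\xi)$ has two prime factors, and in return its proof is short. We take $\xi=\alpha\beta$ with $\beta$ very small, and we remove the condition that $N(\alpha)$ is prime by the Cauchy--Schwarz inequality. What is left involves only linear forms. This use of a small factor goes back to Daboussi and K\'atai \cite{Kat86}, and Frantzikinakis and Host \cite{FH17} applied it to multiplicative functions along linear forms and a quadratic form.

The second prime factor does no harm. The congruences on $q_1$ and $q_2$ make the reduction at these primes nonsplit, and such primes impose the same local conditions as primes of good reduction. For isogenies of degree $5$, the descent in \S\ref{S:descent} is due to Fisher \cite{Fis01}; see also \cite{MS13}. We include a proof that treats the degrees $2$, $3$ and $5$ together.

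For $\ZZ/7\ZZ$ and $\ZZ/9\ZZ$ the modular curve has a cusp of degree $3$. For $\ZZ/10\ZZ$, $\ZZ/12\ZZ$ and $\ZZ/2\ZZ\times\ZZ/8\ZZ$ it has more than one cusp of degree $2$. Our argument can remove a single quadratic factor of the discriminant and no other nonlinear factor, so it does not apply to these five groups.

\section{Descent via an isogeny of prime degree}\label{S:descent}

Let $E/\QQ$ be an elliptic curve with a point $P\in E(\QQ)$ of prime order $\ell$. Let $\phi\colon E\to E'$ be the isogeny with kernel $\langle P\rangle$. By the Weil pairing, the dual isogeny $\hat\phi$ has kernel $\mu_\ell$. The connecting maps in Galois cohomology are homomorphisms
\[
\delta\colon E(\QQ)\to\QQ^\times/(\QQ^\times)^\ell \quad\text{and}\quad \delta'\colon E'(\QQ)\to\Hom(\Gal(\Qbar/\QQ),\ZZ/\ell\ZZ)
\]
with kernels $\hat\phi(E'(\QQ))$ and $\phi(E(\QQ))$, cf.~\cite[\S X.4]{Sil09}. Write $\delta_p$ and $\delta'_p$ for the corresponding maps over $\QQ_p$.

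Put $\epsilon=1$ if $\ell=2$ and $\epsilon=0$ otherwise, so that $|\mu_\ell(\QQ)|=\ell^\epsilon$. The order of the cokernel divided by the order of the kernel is multiplicative under composition. Applying this to $[\ell]=\hat\phi\circ\phi$ on rational points gives
\begin{equation}\label{E:rank}
\rank E(\QQ)=\dim_{\FF_\ell}\delta(E(\QQ))+\dim_{\FF_\ell}\delta'(E'(\QQ))-1-\epsilon.
\end{equation}

We say that $P$ is \emph{singular at $p$} if it reduces to a singular point on a minimal Weierstrass model of $E$ at $p$. Let $\Delta_E$ be the minimal discriminant of $E$.

\begin{lemma}\label{L:local}
Let $p$ be a prime.
\begin{enumerate}
\item\label{I:good}
Suppose that $E$ has good reduction at $p$ and that $P$ does not reduce to the identity (which is automatic if $p\neq\ell$). Then the classes in the image of $\delta_p$ have valuation divisible by $\ell$, and the characters in the image of $\delta'_p$ are unramified.
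\item\label{I:split}
Suppose that $E$ has split multiplicative reduction at $p$. If $P$ is singular at $p$, then $\delta'_p$ is trivial. Otherwise $\delta_p$ is trivial.
\item\label{I:nonsplit}
Suppose that $p\neq\ell$ and that $E$ has nonsplit multiplicative reduction at $p$. If $\ell=2$, suppose also that $P$ is nonsingular at $p$ and that $\ord_p(\Delta_E)$ is even. Then the conclusions of \textup{(\ref{I:good})} hold.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (\ref{I:good}), the closure of $\langle P\rangle$ in the smooth model of $E$ over $\ZZ_p$ is the constant group scheme $\ZZ/\ell\ZZ$. So $\phi$ and $\hat\phi$ extend to isogenies over $\ZZ_p$ whose kernels are $\ZZ/\ell\ZZ$ and its Cartier dual $\mu_\ell$. Their fibers above $\ZZ_p$-points are torsors over $\ZZ_p$, which gives the claim.

In case (\ref{I:split}), write $E=\GG_m/q^\ZZ$ as a Tate curve over $\QQ_p$, cf.~\cite[Chapter~V]{Sil94}. The points with nonsingular reduction are the classes of units. If $P$ is nonsingular, then $\langle P\rangle=\mu_\ell$. So $E'=\GG_m/q^{\ell\ZZ}$, the map $\phi$ is $t\mapsto t^\ell$, and $\hat\phi$ is the natural projection. If $P$ is singular, then $\langle P\rangle$ is generated by the class of some $q_0\in\QQ_p^\times$ with $q_0^\ell=q$. So $E'=\GG_m/q_0^\ZZ$ and $\phi$ is the natural projection. In both cases the projection is surjective on $\QQ_p$-points, so its connecting map is trivial.

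In case (\ref{I:nonsplit}), let $K$ be the maximal unramified extension of $\QQ_p$. It suffices to show that every $\QQ_p$-point of $E$ or $E'$ is the image of a $K$-point under $\hat\phi$ or $\phi$, respectively. The description above is valid over the unramified quadratic extension of $\QQ_p$. One of the two isogenies is a projection and is surjective on $K$-points. The other has the form
\[
\GG_m/q_0^{\ZZ}\to\GG_m/q_0^{\ell\ZZ},\quad t\mapsto t^\ell.
\]
Units of $K$ are $\ell$-th powers, so its image on $K$-points consists of the classes whose valuation is divisible by $\ell$. Put $n=\ord_p(q_0)$. The valuation identifies the component group of the target with $\ZZ/\ell n\ZZ$, on which Frobenius acts by $-1$ since the reduction is nonsplit. The valuation $m$ of a $\QQ_p$-point therefore satisfies $2m\equiv 0\pmod{\ell n}$. If $\ell$ is odd, then $\ell\mid m$. If $\ell=2$, then $n\mid m$, and $n=\ord_p(\Delta_E)$ because $P$ is nonsingular. So $m$ is even.
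\end{proof}

We single out three sets of bad primes of $E$:
\begin{itemize}
\item $\calA$, the primes of additive reduction;
\item $\calP$, the primes of split multiplicative reduction at which $P$ is singular;
\item $\calR$, the other primes of split multiplicative reduction.
\end{itemize}
Suppose that $p\neq\ell$ is a prime of multiplicative reduction at which $P$ is nonsingular. Then $P$ reduces to an element of order $\ell$ in a group of order $p-1$ or $p+1$, according as the reduction is split or not. So $p\in\calR$ implies $p\equiv 1\pmod\ell$, and when $\ell$ is odd we have
\begin{equation}\label{E:split}
p\in\calR \iff p\equiv 1\pmod \ell.
\end{equation}

\begin{lemma}\label{L:bound}
Assume the following.
\begin{enumerate}
\item\label{I:H1} Either $\ell\in\calP$, or $E$ has good reduction at $\ell$ and $P$ does not reduce to the identity there.
\item\label{I:H2} No prime in $\calA$ is congruent to $1$ modulo $\ell$.
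\item\label{I:H3} If $\ell=2$, then at each prime $p$ of nonsplit multiplicative reduction, $P$ is nonsingular and $\ord_p(\Delta_E)$ is even.
\item\label{I:H4} The primes in $\calP$ generate the group $G:=\prod_{r\in\calR}\FF_r^\times/(\FF_r^\times)^\ell$.
\end{enumerate}
Then $E'(\QQ)=\phi(E(\QQ))$ and $\rank E(\QQ)\leq|\calP|+|\calA|-|\calR|-1$.
\end{lemma}
\begin{proof}
By (\ref{I:H1}), the prime $\ell$ lies in neither $\calA$ nor $\calR$. In particular, $G$ has dimension $|\calR|$ over $\FF_\ell$.

Take any $\chi\in\delta'(E'(\QQ))$. It is unramified at each $p\in\calA$, since by (\ref{I:H2}) the field $\QQ_p$ has no ramified cyclic extension of degree $\ell$. By Lemma~\ref{L:local}, $\chi$ is thus unramified at all primes outside $\calR$, and it is locally trivial at the primes in $\calP$. As a Dirichlet character, $\chi$ factors through $G$ and vanishes on $\calP$. So $\chi$ is trivial by (\ref{I:H4}). This proves that $\delta'$ is trivial and hence $E'(\QQ)=\phi(E(\QQ))$.

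Let $V$ be the subgroup of $\QQ^\times/(\QQ^\times)^\ell$ generated by $-1$ and the primes in $\calP\cup\calA$; it has dimension $|\calP|+|\calA|+\epsilon$. By Lemma~\ref{L:local}, the group $\delta(E(\QQ))$ lies in the kernel of the reduction map $V\to G$. This map is surjective by (\ref{I:H4}), and the bound follows from (\ref{E:rank}).
\end{proof}

The next lemma will be used to move within an isogeny class.

\begin{lemma}\label{L:quotient}
Let $E/\QQ$ be given by $y^2=(x-e_1)(x-e_2)(x-e_3)$ with $e_i\in\QQ$, and suppose that $E(\QQ)$ is finite. Let $E_1$ be the quotient of $E$ by $\langle(e_1,0)\rangle$, and let $W\subseteq\QQ^\times/(\QQ^\times)^2$ be the image of the homomorphism on $E(\QQ)$ that is given by $(x,y)\mapsto x-e_1$ for $x\neq e_1$. Then
\[
|E_1(\QQ)|=2|E(\QQ)|/|W|.
\]
If $(e_1-e_2)(e_1-e_3)$ is not a square, then $E_1(\QQ)$ is cyclic.
\end{lemma}
\begin{proof}
The homomorphism is the map $\delta$ for $P=(e_1,0)$, cf.~\cite[Proposition~X.4.9]{Sil09}. So the dual isogeny $E_1(\QQ)\to E(\QQ)$ has kernel of order $2$ and image of index $|W|$. After translating $x$ by $e_1$, the curve $E$ has the form $y^2=x(x^2+Ax+B)$ with $B=(e_1-e_2)(e_1-e_3)$, and $E_1$ is
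\begin{equation}\label{E:quotient}
y^2=x\big(x^2-2Ax+A^2-4B\big).
\end{equation}
The quadratic factor has discriminant $16B$. If $B$ is not a square, then the finite group $E_1(\QQ)$ has a single point of order $2$ and is therefore cyclic.
\end{proof}

\section{Proof of Theorem~\ref{T:examples}}

In each case we apply Lemma~\ref{L:bound} with $P=(0,0)$.

\subsection{A point of order five}

Let $E$ be the curve in part (\ref{I:five}). It is the Tate normal form of a curve with a point $P$ of order $\ell=5$, and the model has discriminant
\[
a^5b^5(a^2-11ab-b^2)=-11\,a^5b^5q_1q_2.
\]
Modulo $a$ the equation becomes $y^2+bxy=x^3$, and modulo $b$ it becomes $y^2-axy=x^3$. Each has a node at $P$ with rational tangents. The primes $11$, $q_1$ and $q_2$ divide the discriminant exactly once, so the reduction at these primes is multiplicative and $P$ is nonsingular. By (\ref{E:split}),
\[
\calA=\emptyset,\quad \calP=\{a,b\},\quad \calR=\{11\}.
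\]
The reduction at $5$ is good. The fifth powers in $\FF_{11}^\times$ are $\pm1$, so $a$ generates $G$. Lemma~\ref{L:bound} shows that $E$ has rank $0$.

Since $E$ has good reduction at $3$, the finite group $E(\QQ)$ injects into $E(\FF_3)$, which has at most $7$ elements. Hence $E(\QQ)=\langle P\rangle$, and $E'(\QQ)=\phi(E(\QQ))$ is trivial.

\subsection{A point of order eight}

With $a$ and $b$ as in part (\ref{I:eight}), put $u=b^2$ and $v=b^2-a^2$. Then
\[
u=p_1^2,\quad v=8p_2p_3,\quad u-v=(195p_0)^2,\quad u+v=17q_1q_2.
\]
We carry out the descent with $\ell=2$ on the curve
\[
E\colon\ y^2=x(x+u^2)(x+v^2).
\]
This model has discriminant $16u^4v^4(u^2-v^2)^2$.

\begin{lemma}\label{L:two by four}
The group $E(\QQ)$ is isomorphic to $\ZZ/2\ZZ\times\ZZ/4\ZZ$. It is generated by the point $R=(uv,uv(u+v))$ together with either one of $(-u^2,0)$ and $(-v^2,0)$.
\end{lemma}
\begin{proof}
Modulo $p_1$, $p_2$ or $p_3$, the equation has the form $y^2=x^2(x+c^2)$ with $c\neq 0$. So these primes lie in $\calP$. The substitution $x=4X$, $y=8Y+4uX$ gives the integral model
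\[
Y^2+uXY=X^3+\tfrac14v^2X^2+\tfrac1{16}u^2v^2X.
\]
It reduces to $Y^2+XY=X^3$ modulo $2$, so $2\in\calP$.

The other bad primes $p$ divide $u^2-v^2$. They are $3$, $5$, $13$, $17$, $p_0$, $q_1$ and $q_2$. Modulo such a $p$ the equation becomes $y^2=x(x+u^2)^2$. The reduction is multiplicative, $P$ is nonsingular, and $\ord_p(\Delta_E)$ is even. The tangents at the node are rational exactly when $-1$ is a square modulo $p$. Hence
\[
\calA=\emptyset,\quad \calP=\{2,p_1,p_2,p_3\},\quad \calR=\{5,13,17\}.
\]
Modulo $5$, $13$ and $17$, the residues of $p_1=b$ are $1$, $2$, $1$, and those of $4p_2=b-a$ are $1$, $2$, $12$. We obtain the following Legendre symbols:
\[
\begin{array}{c|ccc}
 & 5 & 13 & 17\\ \hline
2   & -1 & -1 & +1\\
p_1 & +1 & -1 & +1\\
p_2 & +1 & -1 & -1
\end{array}
\]
The rows generate $\{\pm1\}^3$, so $E$ has rank $0$ by Lemma~\ref{L:bound}.

The points $Q$ with $2Q=P$ are those with $x$-coordinate $\pm uv$, and $R$ is one of them. By Mazur's theorem, $E(\QQ)$ is therefore $\ZZ/2\ZZ\times\ZZ/4\ZZ$ or $\ZZ/2\ZZ\times\ZZ/8\ZZ$. In the second case one such $Q$ would lie in $2E(\QQ)$, so its $x$-coordinate would be a square. This is impossible since $\ord_{p_2}(uv)=1$.
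\end{proof}

Apply Lemma~\ref{L:quotient} with $e_1=-u^2$. The generators $R$ and $(-v^2,0)$ map to $u(u+v)$ and $u^2-v^2$, both of which lie in the square class of $17q_1q_2$. So $|W|=2$. Since $u^2(u^2-v^2)$ is not a square, we have $E_1(\QQ)\cong\ZZ/8\ZZ$. Here $A=v^2-2u^2$ and $B=u^2(u^2-v^2)$, so (\ref{E:quotient}) is the curve in the statement of the theorem.

Now take $e_1=-v^2$. The generators $R$ and $(-u^2,0)$ map to the square classes of $34p_2p_3q_1q_2$ and $-17q_1q_2$. So $|W|=4$. Since $v^2(v^2-u^2)$ is negative, we have $E_1(\QQ)\cong\ZZ/4\ZZ$.

\subsection{A point of order three}

The remaining curves have the form $y^2+a_1xy+a_3y=x^3$, on which $P$ has order $\ell=3$. This model has discriminant $a_3^3(a_1^3-27a_3)$, and $c_4=a_1(a_1^3-24a_3)$. A prime that divides $a_3$ but not $a_1$ lies in $\calP$. At a prime that divides $a_1^3-27a_3$ but not $3a_3$, the reduction is multiplicative and $P$ is nonsingular.

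Let $E$ be the curve in part (\ref{I:twelve}). The integers $a_1$ and $a_3$ are coprime, and
\[
a_1^3-27a_3=(b-6a)^2(3a+b)^2(12a+b)^2.
\]
We have $1729=7\cdot13\cdot19$ and $p_4\equiv p_5\equiv p_6\equiv b\equiv 2\pmod 3$. By (\ref{E:split}),
\[
\calA=\emptyset,\quad \calP=\{3,a,b,p_3\},\quad \calR=\{7,13,19\}.
\]
Modulo $7$, the primes $a\equiv1$ and $b\equiv 6$ are cubes and $3$ is not. Modulo $13$, the prime $a\equiv 1$ is a cube and $b\equiv 6$ is not. Modulo $19$, the prime $a\equiv 2$ is not a cube. So $3$, $b$ and $a$ generate $G$, and $E$ has rank $0$ by Lemma~\ref{L:bound}.

Completing the square puts $E$ in the form $y^2=(x-e_1)(x-e_2)(x-e_3)$ with
\[
e_1=-9a^2b^2,\quad e_2=-\tfrac14b^2(6a+b)^2,\quad e_3=-9a^2(6a+b)^2.
\]
Mazur's theorem gives $E(\QQ)\cong\ZZ/2\ZZ\times\ZZ/6\ZZ$, and hence $E'(\QQ)=\phi(E(\QQ))\cong\ZZ/2\ZZ\times\ZZ/2\ZZ$. The square classes of $e_2-e_1$ and $e_3-e_1$ are those of $-p_2p_6$ and $-30p_1p_5$. They are independent, so $E_1(\QQ)\cong\ZZ/6\ZZ$ by Lemma~\ref{L:quotient}. Finally, the quotient of $E$ by $\langle P,(e_1,0)\rangle$ is $3$-isogenous to $E_1$ and $2$-isogenous to $E'$. An isogeny is an isomorphism on rational torsion of order prime to its degree, so this quotient has Mordell--Weil group $\ZZ/2\ZZ$.

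Now let $E$ be the curve in part (\ref{I:three}). The discriminant is $28a^3b^8p_3$ and $\ord_b(c_4)=3$. So $E$ has good reduction at $3$ and Kodaira symbol $\operatorname{IV}^*$ at $b$. Since $p_3\equiv b\equiv2\pmod3$, we have
\[
\calA=\{b\},\quad\calP=\{a\},\quad\calR=\{7\}.
\]
The prime $a$ is not a cube modulo $7$, so $E$ has rank $0$ by Lemma~\ref{L:bound}. The points of $E(\QQ_b)$ with nonsingular reduction form a pro-$b$ subgroup of index at most $3$. By Mazur's theorem, this subgroup meets $E(\QQ)$ trivially. Hence $E(\QQ)=\langle P\rangle$, and Theorem~\ref{T:examples} is proved.

\section{Proof of Theorem~\ref{T:primes}}

\subsection{Analytic input}

We use three known results.

Let $\Lambda$ be the von Mangoldt function, extended to $\ZZ$ by $\Lambda(-n)=\Lambda(n)$ and $\Lambda(0)=0$. For $y\geq 2$, define $\nu_y(n)=\prod_{p<y}(1-1/p)^{-1}$ if $n$ is divisible by no prime less than $y$, and $\nu_y(n)=0$ otherwise. For a real function $f$ on a finite subset $I$ of an abelian group, the Gowers norm $\|f\|_{U^s(I)}$ is the $2^s$-th root of the average of $\prod_{\omega\in\{0,1\}^s}f(x+\omega_1h_1+\cdots+\omega_sh_s)$ over all $x,h_1,\ldots,h_s$ for which the $2^s$ arguments lie in $I$.

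The first result is due to Leng \cite{Len23} and relies on the inverse theorem of Leng, Sah and Sawhney \cite{LSS24}. We quote it in the form of \cite[Theorem~2.2]{Kai}, taking the field there to be $\QQ$. For all $s\geq2$ and $A>1$,
\begin{equation}\label{E:Gowers}
\|\Lambda-\nu_z\|_{U^s([-H,H]\cap\ZZ)}\ll_{s,A}(\log H)^{-A},\quad\text{where } z=\exp\big((\log H)^{1/10}\big).
\end{equation}

The second is Mitsui's prime number theorem \cite{Mit56}. Fix $\eta>0$. For a positive integer $d$ and an element $\rho\in\OO$ prime to $d$, let $\Pi(Y;d,\rho)$ be the set of $\pi\in\rho+d\OO$ such that $N(\pi)$ is prime and both real conjugates of $\pi$ lie in $(Y,(1+\eta)Y]$. There is a function $I(Y)\asymp Y^2/\log Y$, independent of $d$ and $\rho$, such that for every $A>1$ and all $d\leq(\log Y)^A$,
\begin{equation}\label{E:Mitsui}
|\Pi(Y;d,\rho)|=\frac{I(Y)}{|(\OO/d\OO)^\times|}+O_{A,F,\eta}\big(Y^2(\log Y)^{-A}\big).
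\end{equation}
Mitsui counts totally positive prime elements in boxes $(0,Y_1]\times(0,Y_2]$. Our form follows by taking differences of four such boxes and discarding the $O(Y)$ prime elements in our square whose norm is not prime.

The third is the fundamental lemma of the sieve \cite[Fundamental Lemma~6.3]{IK04}. Let $S$ be a finite set with a subset $S_p$ for each prime $p<y$. For squarefree $d$ composed of such primes, write $|\bigcap_{p\mid d}S_p|=g(d)Z+r_d$, where $g$ is multiplicative and $0\leq g(p)\leq\min(\kappa/p,1/2)$. Then for $s\geq 1$,
\begin{equation}\label{E:sieve}
\Big|S\setminus\bigcup_{p<y}S_p\Big|=\big(1+O_\kappa(e^{-s})\big)\,Z\prod_{p<y}(1-g(p))+O\Big(\sum_{d\leq y^s}|r_d|\Big).
\end{equation}

\subsection{Setup}

Choose a nonzero $u_i\in\OO$ in the kernel of each $\lambda_i$. After multiplying $M$ by a squarefree integer and passing to a coset inside $\Xi$, we may assume the following:
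\begin{itemize}
\item[(a)] $N(\xi)\lambda_1(\xi)\cdots\lambda_k(\xi)$ is prime to $M$ for every $\xi\in\Xi$;
\item[(b)] if $p\nmid M$, then $p>4k$, $p\nmid N(u_1\cdots u_k)$, and each $\lambda_i$ induces a nonzero linear map $\OO/p\OO\to\FF_p$.
\end{itemize}
To see this, write $\Xi=\xi_0+M\OO$ and note that $\lambda_i(M\OO)\subseteq\ZZ$. The product in (a), evaluated at $\xi_0+Mx$, thus depends modulo $p$ only on $x$ modulo $p\OO$. By hypothesis and the Chinese remainder theorem, we can make it nonzero modulo each prime in any given finite set. We also adjust $\alpha_0$ within its original class so that it is prime to the new $M$. Choose $\beta_0\in\OO$ with $\alpha_0\beta_0\in\Xi$; it is prime to $M$ as well.

Since $\lambda_i(1)>0$, we can fix $\eta>0$ such that all the $\lambda_i$ are positive on every totally positive element whose two conjugates have ratio between $(1+\eta)^{-2}$ and $(1+\eta)^2$. From now on, implied constants may depend on all the data fixed so far.

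Let $X$ be large and put
\[
L=\log X,\quad H=XL^{k+3},\quad w=L^3,\quad z=\exp\big((\log H)^{1/10}\big),
\]
\[
\frakA=\Pi(X;M,\alpha_0),\quad \frakB=\Pi(L^{k+2};M,\beta_0).
\]
By (\ref{E:Mitsui}), we have $|\frakA|\asymp X^2/L$ and $|\frakB|\geq L^{2k+2}$. We will find $\xi$ of the form $\alpha\beta$ with $\alpha\in\frakA$ and $\beta\in\frakB$.

Identify $\OO$ with $\ZZ^2$ by choosing a basis, and write $\alpha=\alpha_0+Mx$. In this way we view $\frakA$ as a subset of $\Omega:=[-cX,cX]^2\cap\ZZ^2$ for some constant $c>0$. For $\beta\in\frakB$, define
\[
\psi_{\beta,i}(x)=\lambda_i\big(\beta(\alpha_0+Mx)\big).
\]
This is a polynomial of degree $1$ with integer coefficients of size $O(L^{k+2})$, so $|\psi_{\beta,i}|\leq H$ on $\Omega$. Its values are prime to $M$ by (a). Its linear part is nonzero modulo every prime $p\nmid M$. Indeed, otherwise the nonzero ideal of $\OO/p\OO$ generated by $\beta$ would lie in the line spanned by $u_i$, which is impossible since $u_i$ is a unit modulo $p$. Define
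\[
G_\beta(x)=\prod_{i=1}^k\Lambda(\psi_{\beta,i}(x)),\quad G^y_\beta(x)=\prod_{i=1}^k\nu_y(\psi_{\beta,i}(x)),\quad D_\beta=G_\beta-G_\beta^w.
\]
For $y\in\{w,z\}$, each of these functions is $O(L^k)$ on $\Omega$.

\subsection{Correlations}

Call a pair $(\beta,\beta')\in\frakB^2$ \emph{generic} if the linear parts of the $2k$ polynomials $\psi_{\beta,i}$ and $\psi_{\beta',j}$ are pairwise nonproportional. The linear part of $\psi_{\beta,i}$ has kernel $\QQ\beta^{-1}u_i$ in $F$. So a pair fails to be generic only if $\beta'\in\QQ\beta u_j/u_i$ for some $i$ and $j$. A line in $F$ contains at most one totally positive integral element of prime norm. Hence at most $k^2|\frakB|$ pairs are not generic.

\begin{lemma}\label{L:von Neumann}
Let $\psi_1,\ldots,\psi_{2k}$ be the polynomials attached to a generic pair, listed in any order. Let $f_1=\Lambda-\nu_z$, and let each of $f_2,\ldots,f_{2k}$ be one of $\Lambda$, $\nu_z$ and $\nu_w$. Then
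\[
\sum_{x\in\Omega}\prod_{i=1}^{2k}f_i(\psi_i(x))\ll X^2L^{-2}.
\]
\end{lemma}
\begin{proof}
Choose a prime $n$ with $4H<n\leq 8H$. Restrict each $f_i$ to $[-H,H]$, extend it by zero to $\ZZ/n\ZZ$, and view $\Omega$ as a subset of $(\ZZ/n\ZZ)^2$. This does not change the sum. The determinant of any two of the linear parts is nonzero and $O(L^{2k+4})$, so the linear parts remain pairwise independent modulo $n$.

For any complex functions $g_i$ on $\ZZ/n\ZZ$, we have the generalized von Neumann inequality
\begin{equation}\label{E:GvN}
\Big|\frac1{n^2}\sum_{x\in(\ZZ/n\ZZ)^2}\prod_{i=1}^{2k}g_i(\psi_i(x))\Big|\leq\|g_1\|_{U^{2k}(\ZZ/n\ZZ)}\prod_{i=2}^{2k}\|g_i\|_\infty,
\end{equation}
where the Gowers norm is defined with the usual complex conjugations. We recall the argument. For $j\geq2$, choose a vector $y_j$ at which the linear part of $\psi_j$ is $0$ and that of $\psi_1$ is $1$. Replace $x$ by $x+\sum_jh_jy_j$ and average over the $h_j$. The $j$-th factor does not depend on $h_j$, so one application of the Cauchy--Schwarz inequality for each $j$ removes all the factors but the first. This gives (\ref{E:GvN}) with the $U^{2k-1}$ norm, which is at most the $U^{2k}$ norm.

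The indicator function of the square $\Omega$ is a linear combination of characters of $(\ZZ/n\ZZ)^2$, and the absolute values of the coefficients sum to $O(L^2)$. Up to a constant of modulus $1$, each character is the product of a character evaluated at $\psi_1(x)$ and a character evaluated at $\psi_2(x)$. We absorb these into $f_1$ and $f_2$, which changes neither their $U^{2k}$ norms nor their supremum norms.

Since $n>4H$, every parallelepiped in $\ZZ/n\ZZ$ with vertices in $[-H,H]$ comes from a unique one in $\ZZ$ with vertices in $[-H,H]$. So $\|f_1\|_{U^{2k}(\ZZ/n\ZZ)}$ is at most the norm in (\ref{E:Gowers}). Our sum is therefore $O_A(H^2L^{2k+1-A})$ for every $A>1$, and we take $A=4k+9$.
\end{proof}

\begin{lemma}\label{L:correlation}
For every generic pair $(\beta,\beta')$, we have $\sum_{x\in\Omega}D_\beta(x)D_{\beta'}(x)\ll X^2L^{-2}$.
\end{lemma}
\begin{proof}
For $y,y'\in\{w,z\}$, put $\Sigma(y,y')=\sum_{x\in\Omega}G^y_\beta(x)G^{y'}_{\beta'}(x)$. Expand $D_\beta D_{\beta'}$ into four terms, and use Lemma~\ref{L:von Neumann} to replace the factors $\Lambda$ by $\nu_z$ one at a time. The sum in the lemma becomes
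\begin{equation}\label{E:four terms}
\Sigma(z,z)-\Sigma(z,w)-\Sigma(w,z)+\Sigma(w,w)+O(X^2L^{-2}).
\end{equation}

Fix $y$ and $y'$. For a prime $p<z$, let $J_p$ consist of the polynomials $\psi_{\beta,i}$ if $p<y$, together with the polynomials $\psi_{\beta',i}$ if $p<y'$. Let $S_p$ be the set of $x\in\Omega$ at which some member of $J_p$ is divisible by $p$, and let $g(p)$ be the proportion of such $x$ in $\FF_p^2$. We have $g(p)=0$ if $p\mid M$, and $g(p)\leq 2k/p\leq 1/2$ otherwise. Taking $Z=|\Omega|$, the remainders satisfy $r_d\ll dX$ for $d\leq X$. Apply (\ref{E:sieve}) with $z^s=X^{1/4}$, so that $s\gg L^{9/10}$. After multiplying by the normalizing factors of the $\nu$'s, whose product is $O(L^{2k})$, we obtain
\[
\Sigma(y,y')=|\Omega|\prod_{p<z}\sigma_p+O(X^2L^{-2}),\quad\text{where }\sigma_p=(1-g(p))(1-1/p)^{-|J_p|}.
\]

The product $\sigma:=\prod_{p<w}\sigma_p$ does not depend on $y$ and $y'$, and it is $O((\log w)^{2k})$. Let $\Delta$ be the product of the determinants of all pairs of our $2k$ linear parts. It is a nonzero integer of size $L^{O(1)}$, so it has $O(1)$ prime factors $p\geq w$. For those primes we have $\sigma_p=1+O(1/p)$. For the other primes $p\geq w$, inclusion--exclusion gives $g(p)=|J_p|/p+O(1/p^2)$ and hence $\sigma_p=1+O(1/p^2)$. Therefore $\prod_{w\leq p<z}\sigma_p=1+O(1/w)$.

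Since $w=L^3$, each of the four sums equals $\sigma|\Omega|+O(X^2L^{-2})$. The main terms cancel in (\ref{E:four terms}).
\end{proof}

\subsection{The main term}

\begin{lemma}\label{L:main term}
We have $\sum_{x\in\frakA}G^w_\beta(x)\gg X^2/L$, uniformly for $\beta\in\frakB$.
\end{lemma}
\begin{proof}
For $p<w$, let $S_p$ be the set of $\alpha\in\frakA$ for which $p$ divides $\prod_i\lambda_i(\alpha\beta)$. If $p\mid M$, then $S_p$ is empty and we put $g(p)=0$. If $p\nmid M$, let $g(p)$ be the proportion of units $\alpha$ of $\OO/p\OO$ that satisfy this condition. There are at least $(p-1)^2$ units, and each of the $k$ nonzero linear maps $\alpha\mapsto\lambda_i(\alpha\beta)$ vanishes at $p-1$ nonzero elements. Hence
\[
g(p)\leq k/(p-1)\leq 2k/p\leq 1/2.
\]

Fix $s\geq1$. Let $d\leq w^s$ be squarefree, prime to $M$, and composed of primes less than $w$. Every $\alpha\in\frakA$ is prime to $d$, since $N(\alpha)$ is a prime greater than $X^2$. Summing (\ref{E:Mitsui}) over at most $d^2$ classes modulo $dM$, we find that for all large $A$,
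\[
\Big|\bigcap_{p\mid d}S_p\Big|=g(d)Z+O_A(d^2X^2L^{-A}),\quad\text{where } Z=\frac{I(X)}{|(\OO/M\OO)^\times|}\asymp\frac{X^2}{L}.
\]
Choose $s$, depending only on $k$, so that the factor $1+O(e^{-s})$ in (\ref{E:sieve}) is at least $1/2$. Then choose $A$ so that the remainders sum to $O(X^2L^{-2})$. By Mertens' theorem, the number of $\alpha\in\frakA$ that lie in no $S_p$ is $\gg X^2L^{-1}(\log w)^{-k}$. At each of them we have $G^w_\beta\gg(\log w)^k$.
\end{proof}

We can now finish the proof. Use Lemma~\ref{L:correlation} for the generic pairs and the bound $D_\beta\ll L^k$ for the others. This gives
\[
\sum_{x\in\Omega}\Big(\sum_{\beta\in\frakB}D_\beta(x)\Big)^2\ll|\frakB|^2X^2L^{-2}+|\frakB|X^2L^{2k}\ll|\frakB|^2X^2L^{-2}.
\]
By the Cauchy--Schwarz inequality,
\[
\sum_{x\in\frakA}\sum_{\beta\in\frakB}D_\beta(x)\ll|\frakA|^{1/2}\,|\frakB|XL^{-1}\ll|\frakB|X^2L^{-3/2}.
\]
Comparing with Lemma~\ref{L:main term}, we find that for each large $X$ there is a $\beta\in\frakB$ with
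\[
\sum_{x\in\frakA}G_\beta(x)\gg X^2/L.
\]

A nonconstant polynomial of degree $1$ takes any given value $O(X)$ times on $\Omega$. So there are only $O(XH^{1/2})$ points $x\in\Omega$ at which some $|\psi_{\beta,i}(x)|$ is a proper prime power, some $|\psi_{\beta,i}(x)|$ is at most $X^{1/2}$, or two of the $\psi_{\beta,i}(x)$ are equal. They contribute $o(X^2/L)$ to the last sum. Hence $G_\beta$ is nonzero at some other $\alpha\in\frakA$.

Put $\xi=\alpha\beta\in\Xi$. The integers $p_i:=\lambda_i(\xi)$ are positive by the choice of $\eta$, so they are distinct primes. The primes $q_1:=N(\alpha)$ and $q_2:=N(\beta)$ satisfy $N(\xi)=q_1q_2$ and $q_1\equiv N(\alpha_0)\pmod M$. For large $X$ we have
\[
C<q_2<X^{1/2}<p_i\leq H<X^2<q_1.
\]
This proves Theorem~\ref{T:primes}.

\section{Proof of Theorem~\ref{T:main}}

Each of the ten groups appears in one of the parts of Theorem~\ref{T:examples}. All the curves in that theorem have multiplicative reduction at $p_1$, so $p_1$ divides the denominators of their $j$-invariants. It thus suffices to show that the hypotheses of each part can be satisfied with all the $p_i$ and $q_i$ arbitrarily large.

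\emph{Part \textup{(\ref{I:five})}.} Let $F=\QQ(\sqrt5)$ and $\theta=(11+5\sqrt5)/2$. We have $N(a-b\theta)=a^2-11ab-b^2$ and $\ZZ[\theta]=\ZZ+5\OO$. Define linear maps $a,b\colon F\to\QQ$ by
\[
(1-\theta)\xi=a(\xi)-b(\xi)\theta.
\]
Then $a(1)=b(1)=1$ and $a^2-11ab-b^2=-11N(\xi)$. Let $M=55$ and $\Xi=4+55\OO$. Since $55\OO\subseteq 11\ZZ[\theta]$, the values of $a$ and $b$ on $\Xi$ are integers congruent to $4$ modulo $11$. At $\xi=4$ and $\xi=59$, the product $N(\xi)a(\xi)b(\xi)$ takes the coprime values $4^4$ and $59^4$.

Apply Theorem~\ref{T:primes} to the maps $a$ and $b$ with $\alpha_0=2$. We have $q_1\equiv4$ and $q_1q_2\equiv16$ modulo $5$, so $q_2\equiv 4\pmod 5$ as well.

\emph{Part \textup{(\ref{I:eight})}.} Let $F=\QQ(\sqrt2)$, and define linear maps $a,b\colon F\to\QQ$ by
\[
(1+3\sqrt2)\xi=a(\xi)+b(\xi)\sqrt2.
\]
Then $2b^2-a^2=17N(\xi)$, and the map $(a,b)\colon\OO\to\ZZ^2$ is an isomorphism modulo every integer prime to $17$. Let $M=8\cdot15\cdot13\cdot17$, and let $\Xi$ be the coset defined by
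\[
(a,b)\equiv(1,5)\bmod 8,\quad (a,b)\equiv(0,1)\bmod{15},\quad (a,b)\equiv(0,2)\bmod{13},\quad \xi\equiv6\bmod{17\OO}.
\]
The last condition gives $(a,b)\equiv(6,1)\pmod{17}$. The four maps
\[
a/195,\quad b,\quad (b-a)/4,\quad (b+a)/2
\]
are positive at $\xi=1$ and take integer values on $\Xi$.

Consider their product with $N(\xi)$. It is prime to $2$ and $17$ for every $\xi\in\Xi$. For $p\in\{3,5,13\}$, it is prime to $p$ whenever $p^2\nmid a(\xi)$, and this holds for some $\xi\in\Xi$. Modulo any other prime $p$, it is a nonzero binary form of degree $6$ in $(a,b)$. Such a form cannot vanish on all $p+1\geq 8$ lines through the origin of $\FF_p^2$.

So Theorem~\ref{T:primes} applies with $\alpha_0=3+\sqrt2$, which has norm $7$. Modulo $4$ we have $q_1\equiv3$, $17q_1q_2=2b^2-a^2\equiv 1$ and $195p_0=a\equiv1$. Hence $p_0\equiv q_1\equiv q_2\equiv3\pmod4$.

\emph{Parts \textup{(\ref{I:twelve})} and \textup{(\ref{I:three})}.} We use the following case of the theorem of Green, Tao and Ziegler \cite{GT10,GT12,GTZ12}. Consider finitely many polynomials of degree $1$ in $\ZZ[x_1,x_2]$ whose product has no fixed prime divisor. Suppose that their linear parts are pairwise nonproportional and are all positive at some point of $\RR^2$. Then the polynomials simultaneously take distinct and arbitrarily large prime values.

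For (\ref{I:twelve}), take
\[
a,\quad b,\quad 6a+b,\quad (b-6a)/1729,\quad (3a+b)/10,\quad 12a+b,
\]
viewed as polynomials on the coset of pairs $(a,b)$ congruent to $(1,3)$ modulo $4$, to $(1,2)$ modulo $15$, to $(1,6)$ modulo $91$, and to $(2,12)$ modulo $19$. They take integer values prime to $6$, and they are positive when $b>6a>0$. For $p\in\{5,7,13,19\}$, exactly one of the six numerators is divisible by $p$, and some pair in the coset makes it indivisible by $p^2$. For every other prime $p$, six lines do not cover $\FF_p^2$.

For (\ref{I:three}), take $a$, $b$ and $(b-27a)/28$ on the coset of pairs congruent to $(1,7)$ modulo $8$, to $(1,2)$ modulo $3$, and to $(2,5)$ modulo $7$. They take integer values prime to $6$, and they are positive when $b>27a>0$. The other primes are handled in the same way. Theorem~\ref{T:main} follows.

\end{document}
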